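# Anderson localization of sound in a bubbly liquid

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the acoustic wave equation in $\mathbb R^3$ for a liquid containing identical spherical gas bubbles at random non-overlapping positions. Suppose that the volume fraction of gas is small and that the number of bubbles per cubic Minnaert wavelength exceeds a constant. We prove that Foldy's stop band, apart from small neighbourhoods of its edges, is filled with pure point spectrum. The eigenfunctions decay exponentially, at nearly Foldy's attenuation rate or faster, and waves in this band stay trapped for all time. The number of localized modes above the Minnaert frequency is at least a fixed fraction of the number of bubbles. The main tool is an exact virial inequality: above the Minnaert frequency, moving the bubbles apart lowers the relevant eigenvalues.

## 1. Introduction

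### 1.1 The problem and previous results

Li and Sini [1] proved that a single bubble of radius $\varepsilon$ rings at its Minnaert frequency $\omega_M$ for a time of order $1/\varepsilon$. In [2] they extended the description to all polynomial time scales.

A main motivation for this work is the behaviour of media with many bubbles. For number density $n$, radius $R$ and unit sound speed, Foldy's dispersion relation [3] is
$$k_{\rm eff}^2=\omega^2-\frac{4\pi nR\,\omega^2}{\omega^2-\omega_M^2}.$$
It is negative in the *stop band* $\omega_M^2<\omega^2<\omega_M^2+4\pi nR$. Effective equations of this type have been justified as limits for bounded clouds, at fixed frequency [4] or on bounded time intervals [5]. Such limits do not determine how long sound remains in the actual medium.

The physical prediction is that it remains forever. Sornette and Souillard [6] proposed localization by internal resonances. Ye and Alvarez [7] found it numerically for identical, randomly placed bubbles, in a band above $\omega_M$. For resonant point scatterers, Skipetrov and Sokolov [8] found it numerically once $n\gtrsim0.08\,\omega_M^3$.

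The closest rigorous results are the following.

- Figotin and Klein [9] proved localization of acoustic waves for random perturbations of a periodic medium with a spectral gap.
- Capoferri and Täufer [10] proved band-edge localization for high-contrast spherical inclusions with random radii.
- Ammari, Fu, Jing, Qiu and Uhlmann [11] proved localization for capacitance operators of periodically placed resonators with random material factors, near the upper spectral edge or at large disorder.
- For Schrödinger operators, localization is known for Poisson potentials with bounded single-site bumps [12], and for point interactions on a lattice with random strengths [13].

A bubbly liquid has no underlying lattice, no spectral gap and no random coupling constant. Adding a bubble is not a monotone perturbation. To my knowledge, localization has not been proved for it in any parameter range. We prove it here for the full transmission problem of [1].

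### 1.2 The model

The liquid has density and bulk modulus $1$. The gas has density $1/A$ and bulk modulus $1/M$, where $A\ge4$ and $M\ge1$.

Call $X\subset\mathbb R^3$ *admissible* if its points are more than $2R$ apart. Let $A_X=A$ and $M_X=M$ on $\bigcup_{x\in X}B(x,R)$, and let $A_X=M_X=1$ elsewhere. The pressure satisfies
$$M_X\partial_t^2u=\nabla\cdot(A_X\nabla u).\tag{1}$$
Let $H=-M_X^{-1}\nabla\cdot A_X\nabla$ be the self-adjoint operator on $L^2(M_X\,dx)$ with form domain $H^1(\mathbb R^3)$.

The centres form a Poisson process conditioned on non-overlap, in the following standard sense. Given a bounded Borel set $U$ and an admissible $\zeta\subset U^c$, the *Gibbs distribution in $U$* gives $X=\zeta\cup\{y_1,\dots,y_N\}$, with $y_i\in U$ and $N\ge0$, the weight
$$\Xi^{-1}\frac{n^N}{N!}\,1\{X\text{ admissible}\}\,dy_1\cdots dy_N,\tag{2}$$
where $\Xi$ normalizes. A *hard-sphere process of activity $n$* is a random admissible set whose conditional law given $X\setminus U$ is (2), for every $U$. Such processes exist for all $n$ and $R$ [14]. Their number density is $n(1+O(nR^3))$.

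Write $\lambda=\omega^2$, and set
$$\omega_M^2=\frac3{MR^2},\qquad z=R\sqrt{\lambda M/A},\qquad \mu=A(1-z\cot z),\qquad a(\lambda)=\frac{R\mu}{\mu-1}.$$
For $z<1$ we have $\mu=(\lambda/\omega_M^2)(1+O(z^2))$. So $\mu>1$ is the exact form of the condition $\omega>\omega_M$. The number $a(\lambda)$ is the scattering length of one bubble, and Foldy's relation reads $k_{\rm eff}^2\approx\lambda-4\pi na$.

### 1.3 Results

**Theorem 1.** For every $\eta\in(0,1)$ there is $\gamma>0$, depending only on $\eta$, with the following property. Let $X$ be any hard-sphere process, and define the open interval
$$\mathcal I_\eta=\{\lambda>0:\ z<1,\quad \mu>1,\quad na(\lambda)^3<\gamma,\quad \lambda<(1-\eta)4\pi na(\lambda)\}.$$

(a) Almost surely $\sigma(H)=[0,\infty)$, and the spectrum in $\mathcal I_\eta$ is pure point.

(b) Almost surely, every eigenfunction $\psi$ with eigenvalue $\lambda\in\mathcal I_\eta$ satisfies
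$$\limsup_{|x|\to\infty}\frac{\log\|\psi\|_{L^2(B(x,1))}}{|x|}\le-(1-\eta)\sqrt{4\pi na(\lambda)-\lambda}.$$

(c) For every compact $I\subset\mathcal I_\eta$ there are $C,c>0$ such that, for all $x,y$,
$$\mathbb E\sup_{|f|\le1}\big\|1_{B(x,1)}f(H)1_I(H)1_{B(y,1)}\big\|\le Ce^{-c|x-y|^{1/4}}.$$

The next theorem shows that $\mathcal I_\eta$ is large and carries many modes. Write $B_L=B(0,L)$.

**Theorem 2.** For every $\eta\in(0,\frac12)$ there are $\gamma',c>0$, depending only on $\eta$, with the following property. Suppose that the sound speed $\sqrt{A/M}$ of the gas is at least $\eta$, and that
$$nR^3\le\gamma',\qquad \omega_M^3\le\gamma' n.$$

(a) The interval $\mathcal I_{\eta/2}$ contains $\omega_M^2+4\pi nR\,[\eta,1-\eta]$.

(b) There are at least $cn$ localized modes per unit volume:
$$\liminf_{L\to\infty}\frac{\mathbb E\operatorname{tr}\big(1_{B_L}1_{\mathcal I_{\eta/2}}(H)1_{B_L}\big)}{|B_L|}\ge cn.$$

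The density condition has the form found numerically in [8], with an unspecified constant. In the scaling of [1], we have $R=\varepsilon$ and $A,M\asymp\varepsilon^{-2}$, with $\omega_M$ fixed. Theorem 2 then covers all densities $C\le n\le c\varepsilon^{-3}$. This includes the homogenization regime $n\asymp1/\varepsilon$. It also includes fixed $n$, where the gas fraction is $O(\varepsilon^3)$.

**Corollary 3 (lifetimes).**

(a) Let $u_0,u_1\in L^2$ have compact support, and let $I\subset\mathcal I_\eta$ be compact. The solution of (1) with data $(1_I(H)u_0,1_I(H)u_1)$ satisfies
$$\mathbb E\sup_{t\in\mathbb R}\int_{|x|>L}\big(M_X|\partial_tu|^2+A_X|\nabla u|^2\big)\,dx\le Ce^{-cL^{1/4}}.$$

(b) Let $\psi$ and $\lambda=\omega^2$ be as in Theorem 1(b), and let $0<m<(1-\eta)\sqrt{4\pi na(\lambda)-\lambda}$. Let $u_L$ solve (1) on $\mathbb R^3$ for the finite cloud $X\cap B_L$, with data $(\psi,0)$. Then
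$$\|\nabla_{t,x}(u_L-\psi\cos\omega t)\|_{L^2(\mathbb R^3)}\le C_{\psi,m}(1+|t|)e^{-mL}.$$

Thus a finite cloud holds subwavelength sound for a time exponential in its radius. We make no claim about the spectral type outside $\mathcal I_\eta$.

### 1.4 Method

The new ingredient is the virial inequality of Section 3. It holds for every configuration, including nearly touching bubbles, and gives a Wegner estimate from the positions alone (Section 4). Its derivation is a Rellich–Pohozaev computation. Moving scatterers to obtain a Wegner estimate is also the strategy of [15], where the monotonicity has a different origin.

Section 5 proves decay at an initial length scale. It removes the resonant part of a solution exactly, then combines an Agmon estimate with a capacity bound in the spirit of Dyson [16] and Rauch–Taylor [17]. Sections 6 and 7 give a self-contained variant of the multiscale analysis of [18, 19, 20].

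## 2. Preliminaries

### 2.1 Normalization

Fix $\eta$ and $\lambda_0\in\mathcal I_\eta$. A common rescaling of length and time preserves $A$, $M$, $z$, $\mu$, $na^3$ and $\lambda/(na)$. In Sections 2–7 we rescale so that $4\pi na(\lambda_0)=1$. Put $\alpha=a(\lambda_0)$ and $m_*=\sqrt{1-\lambda_0}$. Then
$$R<\alpha<\sqrt{4\pi\gamma},\qquad n=\frac1{4\pi\alpha},\qquad \sqrt\eta<m_*<1 .$$
We take $\gamma$, and hence $\alpha$, small depending only on $\eta$. In particular $n\ge1$ and $R\le1/10$.

Fix a compact interval $J\subset\mathcal I_\eta\cap(0,1)$, with $\lambda_0$ in its interior, such that
$$|J|\le\min(\alpha,M^{-2}),\qquad |a(\lambda)-\alpha|\le\alpha^2\quad(\lambda\in J).\tag{3}$$
In Sections 2–6, $C$ and $c$ are absolute constants. The symbol $o(1)$ denotes a quantity tending to zero with $\alpha$, uniformly in all parameters except $\eta$. The norm $\|\cdot\|_O$ is that of the unweighted space $L^2(O)$.

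Let
$$q_\lambda(u,v)=\int (A_X\nabla u\cdot\nabla v-\lambda M_Xuv),\qquad q_\lambda(v)=q_\lambda(v,v).$$
A *$\lambda$-solution* in a ball $O$ is a real $u\in H^1(O)$ with $q_\lambda(u,v)=0$ for all $v\in H^1_0(O)$. A $\lambda$-solution on $\mathbb R^3$ is one in every ball. Events defined by the existence of a frequency and a solution are projections of Borel sets in Polish spaces, so they are universally measurable.

### 2.2 The point process

Summing over $k$-tuples $y$ of distinct points of $X\cap U$, formula (2) gives, for $h\ge0$,
$$\mathbb E\sum_y h(y,X\setminus y)=n^k\int_{U^k}\mathbb E\big[h(y,X)\,1\{X\cup y\text{ admissible}\}\big]\,dy.\tag{4}$$
In particular, the $k$-point correlation functions are at most $n^k$.

Let $Q$ be a cube at distance at least $1$ from $U^c$. Put $N=\#(X\cap Q)$ and $\nu=n|Q|$. By (4), $\mathbb EN\ge\nu(1-CnR^3)$ and $\mathbb EN^2\le\nu^2+\nu$. Hence
$$\mathbb E(N-\nu)^2\le\nu+C\alpha^2\nu^2.\tag{5}$$

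### 2.3 One bubble

Inside a bubble, a $\lambda$-solution satisfies the *gas equation* $\Delta u+(z/R)^2u=0$. Across the sphere, $u$ is continuous and $\partial_ru^+=A\,\partial_ru^-$. Its spherical harmonic component $u_l$ of degree $l$ therefore satisfies
$$R\,\partial_ru_l^+=\Lambda_lu_l\quad\text{at }r=R,\qquad \Lambda_l=A\,\frac{zj_l'(z)}{j_l(z)},$$
where $j_l$ is the spherical Bessel function.

**Lemma 4.** Let $\lambda\in J$, and consider a single bubble $B_R$.

(a) $\Lambda_0=-\mu<-1$, and $2l\le\Lambda_l\le Al$ for $l\ge1$.

(b) Let $0<g\le\frac12$ and $|E|\le2$. Suppose that $u\in H^1(B_{R+g})$ satisfies the gas equation in $B_R$, the transmission conditions, and $-\Delta u=Eu$ for $r>R$. Then
$$\|u\|_{B_R}^2\le Cg^{-1}\|u\|^2_{B_{R+g}\setminus B_R}.$$

(c) The radial $\lambda$-solution $\phi$ vanishes at a radius $b\in(R,a(\lambda)]$ with $b=\alpha(1+o(1))$. Moreover $\|\phi\|_{B_b}\le\|\phi\|_{B_{2b}\setminus B_b}$.

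*Proof.* (a) The positive zeros $\zeta_{l,k}$ of $j_l$ satisfy $\zeta_{l,k}\ge k\pi$. The product formula gives
$$\frac{zj_l'(z)}{j_l(z)}=l-\sum_{k\ge1}\frac{2z^2}{\zeta_{l,k}^2-z^2}.$$
For $l=0$ the sum is $1-z\cot z$. For every $l$ it lies between $0$ and $1-\cot1<\frac12$. Since $A\ge4$, (a) follows. The formula also shows that $\mu$ increases with $\lambda$. Thus $a$ decreases, and $\mathcal I_\eta$ is an interval.

(b) It suffices to treat one spherical harmonic, with radial profile $f$. On each side of $R$ we have $(r^2f')'=(l(l+1)-\kappa^2r^2)f$, where $\kappa^2$ is $z^2/R^2$ or $E$. In both cases $\kappa^2r^2\le2$. For $l\ge1$ the coefficient is nonnegative, and the sign of $f'$ is preserved at $R$. So $|f|$ is increasing and the bound follows.

For $l=0$ put $w=rf$. Inside the bubble $|w|$ is increasing, so $\int_0^Rw^2\le Rw(R)^2$. Outside, $w''=-Ew$. Rescaling to a unit interval and using compactness gives $w(R)^2\le Cg^{-1}\int_R^{R+g}w^2$.

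(c) For $w=r\phi$ we have $w'(R^+)/w(R)=(1-\mu)/R=-1/(a-R)$. After normalization, $w=\sin\omega(r-b)$ for $r\ge R$, where
$$b=R+\omega^{-1}\arctan\big(\omega(a-R)\big)=a+O(a^3).$$
Since $|w|$ increases on $[0,R]$, we have $|w(r)|\le\sin\omega(b-r)=w(2b-r)$ for $0\le r\le b$. Square and integrate. ∎

## 3. The virial inequality

Let $\rho\ge20$, let $Y=\{y_1,\dots,y_N\}\subset B_{\rho/2}$ be admissible, and put $\Omega=B_\rho\setminus\bigcup_j\overline{B(y_j,R)}$. Let $u_{jl}$ be the degree $l$ component of the trace of $u$ on the $j$th sphere. Let $\|u_{jl}\|$ be its $L^2$ norm for surface measure.

For $\lambda\in J$, define the operator $P(\lambda,Y,\rho)$ on $L^2(\Omega)$ by the form
$$\int_\Omega|\nabla u|^2+\frac1R\sum_{j,l}\Lambda_l\|u_{jl}\|^2,\qquad u\in H^1(\Omega),\quad u|_{\partial B_\rho}=0.\tag{6}$$
The boundary term is the minimum of $\int_{\rm gas}(A|\nabla u|^2-\lambda Mu^2)$ over all extensions of $u$ into the bubbles. The minimizer solves the gas equation.

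By Lemma 4(a), the form is closed and semibounded, and $P$ has compact resolvent. Let $E_1\le E_2\le\cdots$ be its eigenvalues. Eigenfunctions, extended by the minimizer, solve an elliptic transmission problem. They are therefore smooth up to $\partial\Omega$.

We say that a configuration has *gaps at least $g$* if its points are at least $2R+g$ apart.

**Proposition 5.**

(a) At most $N+C\rho^3$ eigenvalues are $\le2$.

(b) Each $E_k$ is continuous, piecewise analytic and nonincreasing in $\lambda$. If $Y$ has gaps at least $g\in(0,1]$, then $|\partial_\lambda E_k|\le CM/g$ wherever $|E_k|\le2$.

(c) For $0<\delta\le1$,
$$\big|\{s\in[0,1]:\ \operatorname{dist}\big(\lambda,\sigma(P(\lambda,e^sY,e^s\rho))\big)\le\delta\}\big|\le C(N+\rho^3)^3\,\delta .$$

In (c) the radius $R$ of the bubbles is held fixed.

*Proof.* Let $\hat u\in H_0^1(B_\rho)$ denote the harmonic extension of $u$ into the bubbles. Its Dirichlet energy in the bubbles is $R^{-1}\sum l\|u_{jl}\|^2$.

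(a) Impose the $N$ conditions $u_{j0}=0$. Then (6) is at least $\|\nabla\hat u\|^2$, while $\|u\|_\Omega\le\|\hat u\|$. The min–max principle reduces the claim to counting Dirichlet eigenvalues of $-\Delta$ in $B_\rho$.

(b) We use analytic perturbation theory [21, Ch. VII, §4]. For a self-adjoint analytic family of closed forms with fixed domain and compact resolvent, the ordered eigenvalues are continuous and piecewise analytic. Their derivatives are given by the derivative of the form on a normalized eigenfunction. Here this gives $\partial_\lambda E_k=-M\|u\|^2_{\rm gas}$. Apply Lemma 4(b) to the disjoint shells of width $g/2$.

(c) *Step 1: the derivative under dilation.* Take a smooth vector field $V$ equal to the constant $y_j$ near $\overline{B(y_j,R)}$ and equal to $x$ near $\partial B_\rho$. For small $t$, the map $x\mapsto x+tV(x)$ sends $\Omega$ to the domain with parameters $((1+t)Y,(1+t)\rho)$. It moves each bubble rigidly, so it preserves the boundary term in (6).

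Pulling back and conjugating by the square root of the Jacobian gives an analytic family as in (b). For an eigenvalue branch $E$ with real normalized eigenfunction $u$, the derivative is
$$\dot E=\int_\Omega T:\nabla V,\qquad T=(|\nabla u|^2-Eu^2)\,\mathrm{Id}-2\,\nabla u\otimes\nabla u .$$
Since $-\Delta u=Eu$, we have $\operatorname{div}T=0$. The field $x-V$ vanishes on $\partial B_\rho$ and equals $Re_r$ on each small sphere. The divergence theorem gives
$$\dot E=\int_\Omega|\nabla u|^2-3E+R\sum_j\int_{\partial B(y_j,R)}\big(|\nabla_{\tan}u|^2-(\partial_ru)^2-Eu^2\big).$$
The form (6) takes the value $E$ on $u$. Using this and expanding in spherical harmonics, we obtain
$$-\dot E=2E+\frac1R\sum_{j,l}\big[\Lambda_l^2+\Lambda_l-l(l+1)+ER^2\big]\|u_{jl}\|^2.\tag{7}$$

*Step 2: the sign.* For $l=0$,
$$\Lambda_0^2+\Lambda_0=\mu(\mu-1)=\frac Ra\,\Lambda_0^2 .$$
This is positive precisely because we are above the Minnaert frequency. For $l\ge1$, Lemma 4(a) gives
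$$\Lambda_l^2+\Lambda_l-l(l+1)\ge\tfrac12\Lambda_l^2\ge\frac R{2a}\Lambda_l^2 .$$
Put $\Sigma=\sum_{j,l}\Lambda_l^2\|u_{jl}\|^2$. Since $|\Lambda_l|\ge1$ and $\frac1{2a}-R\ge1$, identity (7) yields
$$-\dot E\ge2E+\Sigma\qquad\text{whenever }E\ge-1.\tag{8}$$

*Step 3: small $|E|$.* In $B_\rho$,
$$-\Delta\hat u=Eu1_\Omega-\sum_j\sigma_j\,dS,\qquad \sigma_j=R^{-1}\sum_l(\Lambda_l-l)u_{jl}.$$
Because $|\Lambda_l-l|\le|\Lambda_l|$, we have $\sum_j\|\sigma_j\|_{L^1}\le\sqrt{4\pi N\Sigma}$.

The Dirichlet Green function of $B_\rho$ lies between $0$ and $1/(4\pi|x-y|)$. Its $L^2$ norm in $x$ is thus at most $\sqrt{\rho/(2\pi)}$. The first Dirichlet eigenvalue is $\pi^2/\rho^2$. Hence
$$1\le\|\hat u\|\le|E|\rho^2/\pi^2+\sqrt{2\rho N\Sigma}.$$
If $|E|\le\rho^{-2}$, this forces $N\ge1$ and $\Sigma\ge1/(3\rho N)$.

*Step 4: conclusion.* Let $e_k(s)=E_k(\lambda,e^sY,e^s\rho)$ and $\theta=1/(100(N+1)\rho^2)$. Apply Steps 1–3 to $(e^sY,e^s\rho)$. For almost every $s\in[0,1]$,
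$$e_k(s)\ge-\theta\quad\Longrightarrow\quad e_k'(s)\le-\theta .$$
If $\delta<\theta$, the window $[\lambda-\delta,\lambda+\delta]$ lies above $-\theta$. So $e_k$ crosses it at most once and spends a time at most $2\delta/\theta$ in it. This bound is trivial if $\delta\ge\theta$. By (a), only $k\le N+C\rho^3$ can contribute. ∎

## 4. The Wegner estimate

For $x\in\mathbb Z^3$, $r\ge10$ and $K\ge1$, call $(x,r)$ *$(\lambda,K)$-resonant* if some $\lambda$-solution in $B(x,r)$ satisfies
$$\|u\|_{B(x,r-5)}>K\,\|u\|_{B(x,r-1)\setminus B(x,r-5)}.$$

**Proposition 6.** Let $10\le r,r'\le L$ and $|x-x'|\ge10L$. For any Gibbs distribution in a set containing $B(x,5L)\cup B(x',5L)$,
$$\mathbb P\big(\exists\lambda\in J:\ (x,r)\text{ and }(x',r')\text{ are both }(\lambda,K)\text{-resonant}\big)\le Cn^2L^3K^{-1/20}.$$

*Proof.* Put $g=K^{-1/20}$. We may assume that $n^2L^3g$ is below a small absolute constant. Then $g$ is small and $L^3\le1/g$.

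Let $\mathcal G_x$ be the event that $X\cap B(x,5L)$ has at most $1/g$ points and gaps at least $g$. By (4) and Markov's inequality, $\mathbb P(\mathcal G_x^c)\le Cn^2L^3g$, and likewise for $x'$. Translate so that $x=0$, and write
$$P_s(\lambda)=P(\lambda,\,X\cap B_{e^sr},\,2e^sr),\qquad 0\le s\le1 .$$

*Step 1: a resonance gives a quasimode.* Put $\delta=g^{17}$. We claim that if $\mathcal G_0$ holds and $(0,r)$ is $(\lambda,K)$-resonant, then
$$\operatorname{dist}(\lambda,\sigma(P_s(\lambda)))\le\delta\qquad\text{for all }s\in[0,1].\tag{9}$$

Let $W$ be the union of $B_{r-3}$ and those balls $B(y,R+g/2)$, $y\in X$, which meet it. Let $\chi$ be the mollification of $1_W$ at scale $g/4$. Then $|\nabla\chi|\le C/g$ and $|\Delta\chi|\le C/g^2$. The support of $\nabla\chi$ is at distance at least $g/4$ from the gas and from the complement of the shell $B_{r-1}\setminus B_{r-5}$.

Let $u$ be the resonant solution. Then $\chi u$ is in the domain of every $P_s(\lambda)$. Caccioppoli's inequality in the liquid gives
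$$\|(P_s(\lambda)-\lambda)\chi u\|_\Omega=\|2\nabla\chi\cdot\nabla u+u\Delta\chi\|\le Cg^{-2}K^{-1}\|u\|_{B_{r-5}}.$$
By Lemma 4(b), $0<\|u\|_{B_{r-5}}\le Cg^{-1/2}\|\chi u\|_\Omega$. This proves (9).

*Step 2: the resonant frequencies of the second ball.* Suppose that $\mathcal G_{x'}$ holds, and apply Step 1 at $x'$ with $s=0$. The functions $E_k(\lambda)-\lambda$ have slope at most $-1$. By Proposition 5(a), the resonant frequencies of $(x',r')$ lie in at most $C/g$ intervals $J'\subset J$. By (3), each has length at most
$$\min(2\delta,M^{-2})\le\sqrt{2\delta}/M .$$
These intervals depend only on $X\cap B(x',5L)$.

Condition on $X\setminus B_{5L}$. Fix one interval $J'$ and a point $\lambda'\in J'$. Let $\mathcal B$ be the event that $\mathcal G_0$ holds and $(0,r)$ is resonant at some $\lambda\in J'$. It suffices to prove $\mathbb P(\mathcal B)\le Cg^3$.

By Proposition 5(b), moving $\lambda$ to $\lambda'$ shifts the eigenvalue in (9) by at most $C\sqrt\delta/g$. Therefore, for every $s\in[0,1]$,
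$$\mathcal B\subset\mathcal G_0\cap\mathcal A_s,\qquad \mathcal A_s=\{\operatorname{dist}(\lambda',\sigma(P_s(\lambda')))\le g^7\}.$$

*Step 3: averaging over dilations.* Fix a smooth $\beta$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $0\le s\le s_0:=cg$, define
$$\Phi_s(y)=y+(e^s-1)\beta(|y|/L)\,y .$$
This is a diffeomorphism with $\|\nabla\Phi_s-\mathrm{Id}\|\le Cs$. It equals $e^sy$ on $B_L$ and is the identity outside $B_{2L}$.

Write $\mathbb P(\mathcal G_0\cap\mathcal A_s)$ using (2) with $U=B_{5L}$, and substitute $y_i=\Phi_s(y_i')$. Only $N\le1/g$ occurs, so the Jacobian is at most $(1+Cs)^N\le C$. The new configuration is admissible, because $(2R+g)/(1+Cs)>2R$ and points near $\partial U$ do not move. Thus
$$\mathbb P(\mathcal B)\le C\,\mathbb P(\Phi_sX\in\mathcal A_s,\ N\le1/g).$$
For the configuration $\Phi_sX$, the operator $P_s(\lambda')$ is $P(\lambda',e^sY,2e^sr)$ with $Y=X\cap B_r$. Average over $s\in[0,s_0]$ and apply Proposition 5(c):
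$$\mathbb P(\mathcal B)\le Cs_0^{-1}g^{-3}g^7\le Cg^3 .\qquad∎$$

## 5. The initial scale

For $y\in\mathbb Z^3$ put $F_u(y)=\|u\|_{B(y,1)}$. These unit balls cover $\mathbb R^3$. Call $(x,L)$ *$(\lambda,m)$-good* if every $\lambda$-solution in $B(x,L+1)$ satisfies
$$F_u(x)\le e^{-mL}\max\{F_u(y):\ y\in\mathbb Z^3,\ |y-x|\le L\}.$$
Otherwise call it *bad*. This property depends only on $X\cap B(x,L+2)$.

**Proposition 7.** Let $L_0=(\log(1/\alpha))^4$ and $m_0=(1-\eta/4)m_*$. Let $L_0\le L\le L_0^2$. For any Gibbs distribution in a set containing $B(x,5L)$,
$$\mathbb P\big((x,L)\text{ is }(\lambda,m_0)\text{-good for all }\lambda\in J\big)\ge1-\alpha^{1/10}.$$

*Proof.* Take $x=0$, and put $h=\alpha^{1/4}$ and $d=\alpha^{3/4}$.

*Step 1: typical configurations.* Tile space by cubes of side $h$, and consider the cubes meeting $B_L$. Let $N_Q$ count the centres in $Q$ at distance at least $d$ from $\partial Q$. Call $Q$ *sparse* if $N_Q<(1-\alpha^{1/32})nh^3$.

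We have $nh^3=\alpha^{-1/4}/(4\pi)$ and $d/h=\alpha^{1/2}$. By (5), a cube is sparse with probability at most $C\alpha^{3/16}$. The union $Z$ of the sparse cubes therefore satisfies
$$\mathbb P(|Z|>\alpha^{1/16})\le CL^3\alpha^{1/8}.$$
The probability that two centres in $B_{L+2}$ are within distance $4d$ is at most $Cn^2d^3L^3\le CL^3\alpha^{1/4}$.

These two probabilities sum to less than $\alpha^{1/10}$. Assume that neither event occurs. Fix $\lambda\in J$, and let $b$ be as in Lemma 4(c).

*Step 2: coercivity.* Let $\mathcal V$ consist of those $v\in H^1_0(B_{L-1})$, extended by zero, whose mean $\bar v_j(r)$ over $\partial B(x_j,r)$ vanishes for every centre $x_j$ and every $r\le b$. We claim that
$$q_\lambda(v)\ge(m_*^2-o(1))\|v\|^2\qquad(v\in\mathcal V).\tag{10}$$

In each bubble, the Poincaré inequality on spheres gives $\int v^2\le\frac12R^2\int|\nabla v|^2$. Since $\lambda MR^2=Az^2\le A$ and $A\ge4$, it follows that $q_\lambda(v)\ge\|\nabla v\|^2-\lambda\|v\|^2$. It remains to show that $\|v\|\le(1+o(1))\|\nabla v\|$.

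Since $\bar v_j(b)=0$, the Cauchy–Schwarz inequality gives
$$4\pi b\,|\bar v_j(r)|^2\le\|\nabla v\|^2_{B(x_j,d)}\qquad(r\le d).$$
Let $Q$ be a cube that is not sparse. Let $W$ be the union of its $N_Q$ disjoint balls $B(x_j,d)$, so that $|W|\ge c\alpha^2$. Write $v_W$ and $v_Q$ for the means of $v$ over these sets. Then
$$|v_W|^2\le\frac{\|\nabla v\|_Q^2}{4\pi bN_Q}\le(1+o(1))h^{-3}\|\nabla v\|_Q^2 .$$
The Sobolev–Poincaré inequality gives
$$|v_W-v_Q|\le|W|^{-1/6}\|v-v_Q\|_{L^6(Q)}\le C\alpha^{-1/3}\|\nabla v\|_Q .$$
Combining these bounds,
$$\|v\|_Q\le\|v-v_Q\|_Q+h^{3/2}|v_Q|\le\big(Ch+C\alpha^{1/24}+1+o(1)\big)\|\nabla v\|_Q .$$
On the sparse cubes, $\|v\|_Z^2\le|Z|^{2/3}\|v\|_{L^6}^2\le o(1)\|\nabla v\|^2$. Summing proves (10).

*Step 3: removing the resonant part.* Let $u$ be a $\lambda$-solution in $B_{L+1}$, and let $x_j$ run over $X\cap B_L$. The spherical mean of $u$ about $x_j$ is a radial solution in $B(x_j,2d)$. By Lemma 4(c) it vanishes at radius $b$.

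Let $u^j\in H^1$ be this spherical mean on $B(x_j,b)$, extended by zero, and put $\tilde u=u-\sum_ju^j$. Then $\tilde u$ has vanishing spherical means in every $B(x_j,b)$. By orthogonality and Lemma 4(c),
$$\|\tilde u\|_{B_{L-2}}\le\|u\|_{B_{L-1}},\qquad \|u\|_{B_1}\le2\|\tilde u\|_{B_2}.\tag{11}$$
For $v\in\mathcal V$ we have $q_\lambda(u^j,v)=0$, because $u^j$ and the coefficients are radial in $B(x_j,b)$. Hence
$$q_\lambda(\tilde u,v)=0\qquad(v\in\mathcal V).\tag{12}$$

*Step 4: a weighted estimate.* Let $\Psi$ be the identity outside the balls $B(x_j,d)$. Inside each of them, let it act radially by $r\mapsto d(r-b)_+/(d-b)$. It has Lipschitz constant $1+o(1)$ and moves points by at most $b$. With $m_1=(1-\eta/8)m_*$, put
$$w(y)=\big(e^{-m_1|\Psi(y)|}-e^{-m_1(L-3)}\big)_+ .$$
This weight is supported in $B_{L-2}$ and is constant on each $B(x_j,b)$. It satisfies
$$|\nabla w|\le(m_1+o(1))w+Ce^{-m_1L}.$$

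Both $w\tilde u$ and $w^2\tilde u$ lie in $\mathcal V$. Take $v=w^2\tilde u$ in (12). Since $\nabla w=0$ in the gas, this gives $q_\lambda(w\tilde u)=\|\tilde u\nabla w\|^2$. By (10),
$$(m_*-m_1-o(1))\|w\tilde u\|\le Ce^{-m_1L}\|\tilde u\|_{B_{L-2}} .$$
Now $m_*-m_1\ge\eta^{3/2}/8$, and $w\ge c$ on $B_2$. Using (11), we obtain
$$F_u(0)\le C\eta^{-3/2}L^{3/2}e^{-m_1L}\max_{|y|\le L}F_u(y).$$
For small $\alpha$, the coefficient is at most $e^{-m_0L}$. ∎

## 6. Induction on scales

**Lemma 8.** Let $\ell\ge L_0$ and $\sqrt\eta/2\le m\le1$. Put $L=\ell^2$, $K=e^{\sqrt\ell}$ and $S=\lceil\sqrt\ell\,\rceil$. Assume the following.

1. No $(x,r)$ with integer $r\in[10,L]$ is $(\lambda,K)$-resonant.
2. There do not exist $2S$ lattice points $y$ with $|y-x|\le L$, at mutual distances at least $10\ell$, such that every $(y,\ell)$ is $(\lambda,m)$-bad.

Then $(x,L)$ is $(\lambda,m-C_1\ell^{-1/2})$-good, where $C_1$ is an absolute constant.

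*Proof.* For a $\lambda$-solution $u$ in $B(x,L+1)$, let $G(t)=\max_{|y-x|\le t}F_u(y)$.

By assumption 2, the bad points lie in at most $2S$ balls of radius $10\ell$. Call an integer $r\in[10,L-\ell]$ *clear* if no bad point satisfies $r-6\le|y-x|\le r$. At least $L-CS\ell$ integers are clear.

For a clear $r$, use non-resonance and then goodness:
$$G(r-6)\le CKL^{3/2}\max_{r-6\le|y-x|\le r}F_u(y)\le e^{-m\ell+2\sqrt\ell}\,G(r+\ell).$$
A greedy choice gives at least $(L-CS\ell)/(\ell+7)\ge\ell-C\sqrt\ell$ clear integers spaced at least $\ell+6$ apart. Chaining the inequalities gives $G(0)\le e^{-mL+C_1\ell^{3/2}}G(L)$. ∎

**Proposition 9.** Let $m_\infty=(1-\eta/2)m_*$. For any hard-sphere process, all $L\ge L_0^2$ and all $|x-x'|\ge10L$,
$$\mathbb P\big(\exists\lambda\in J:\ (x,L)\text{ and }(x',L)\text{ are both }(\lambda,m_\infty)\text{-bad}\big)\le e^{-L^{1/4}/30}.$$

*Proof.* Define $m(L)=m_0$ on $[L_0,L_0^2)$, and recursively $m(\ell^2)=m(\ell)-C_1\ell^{-1/2}$. For small $\alpha$,
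$$m(L)\ge m_0-2C_1L_0^{-1/2}\ge m_\infty .$$
Let $p(L)$ be the supremum of the probability in the statement, with $m(L)$ in place of $m_\infty$. The supremum is over all $|x-x'|\ge10L$ and all Gibbs distributions in sets containing $B(x,5L)\cup B(x',5L)$. Proposition 7 gives $p(L)\le\alpha^{1/10}\le L^{-13}$ on $[L_0,L_0^2)$.

Suppose that $p(\ell)\le\ell^{-13}$, and let $L=\ell^2$. If both large balls are bad at some $\lambda$, then either assumption 1 of Lemma 8 fails for both, or assumption 2 fails for one of them.

Proposition 6 bounds the first alternative, with at most $L^2$ choices of radii. For the second, group the $2S$ points into $S$ pairs. The balls $B(y,5\ell)$ are disjoint, so successive conditioning bounds the probability for each choice of points by $p(\ell)^S$. Therefore
$$p(L)\le Cn^2L^5e^{-\sqrt\ell/20}+2\big(CL^6p(\ell)\big)^S .$$
Here $CL^6p(\ell)\le C/\ell\le e^{-1}$, and $n\le1/\alpha\le e^{\ell^{1/4}}$. For small $\alpha$ it follows that
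$$p(L)\le e^{-\sqrt\ell/30}=e^{-L^{1/4}/30}\le L^{-13}.$$
This closes the induction. The bound passes to the infinite process by conditioning. ∎

## 7. Proofs of Theorem 1 and Corollary 3

In this section constants may depend on all parameters of the model. Countably many intervals $J$ cover $\mathcal I_\eta$, and finitely many cover a compact subset. It therefore suffices to work in one $J$.

We use two standard estimates. The first is Caccioppoli's inequality,
$$\|\nabla v\|_{B(y,1)}\le C\big(\|v\|_{B(y,2)}+\|Hv\|_{B(y,2)}\big).\tag{13}$$
For the second, the Sobolev inequality for the Dirichlet form of $H$ implies $\|e^{-tH}\|_{L^2\to L^\infty}\le Ct^{-3/4}$ [22, §2.4]. Hence $(1+H)^{-1}$ maps $L^2$ to $L^\infty$. For Borel sets $B$ it follows that
$$\|1_Bf(H)\|_{\rm HS}\le C|B|^{1/2}\sup_{\lambda\ge0}\,(1+\lambda)|f(\lambda)|.\tag{14}$$
The constants in (13) and (14) do not depend on $X$.

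**The spectrum.** By (2), a ball $B$ contains no centre with conditional probability at least $e^{-n|B|}$. So almost surely there are arbitrarily large bubble-free balls. Plane waves cut off inside these balls form Weyl sequences, and $\sigma(H)=[0,\infty)$.

**Decay of solutions.** By Proposition 9 and the Borel–Cantelli lemma, the following holds almost surely. For every $x\in\mathbb Z^3$, all large integers $L$, all $y$ with $10L\le|y-x|\le L^2$ and all $\lambda\in J$, at least one of $(x,L)$ and $(y,L)$ is $(\lambda,m_\infty)$-good.

Let $u\ne0$ be a $\lambda$-solution on $\mathbb R^3$, with $\lambda\in J$ and $F_u(y)\le C(1+|y|)^2$. Choose $x$ with $F_u(x)>0$. Then $(x,L)$ is bad for all large $L$, so every $(y,L)$ in the annulus is good.

For large $t=|y-x|$, take $L=\lceil\sqrt{2t}\,\rceil$. Starting from $y$, we can apply goodness $\lfloor t/L\rfloor-10$ times without leaving the annulus. This gives
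$$F_u(y)\le Ct^2e^{-m_\infty(t-11L)}.$$
By (13), $u\in H^1(\mathbb R^3)$, so $u$ is an eigenfunction. By (3), $4\pi na(\lambda)-\lambda=m_*^2+O(\alpha)$, and hence $m_\infty\ge(1-\eta)\sqrt{4\pi na(\lambda)-\lambda}$. Applying this to the real and imaginary parts of an eigenfunction proves (b).

**Pure point spectrum.** Let $\mathcal K$ be the Hilbert space with squared norm $\int(1+|x|)^{-4}(v^2+|\nabla v|^2)$. By (13) and (14), $1_J(H)$ is Hilbert–Schmidt from $L^2(M_X\,dx)$ to $\mathcal K$.

Let $v\in L^2$ be real, with spectral measure $\nu_v$. For a partition $\{\Delta_i\}$ of $J$, the vectors $1_{\Delta_i}(H)v$ are orthogonal. The Cauchy–Schwarz inequality then gives
$$\sum_i\|1_{\Delta_i}(H)v\|_{\mathcal K}\le C\|v\| .$$
So $\Delta\mapsto1_\Delta(H)v$ is a $\mathcal K$-valued measure of finite variation on $J$, absolutely continuous with respect to $\nu_v$. The Radon–Nikodym theorem holds for such Hilbert-space-valued measures, so
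$$1_\Delta(H)v=\int_\Delta u_\lambda\,d\nu_v(\lambda),\qquad u_\lambda\in\mathcal K .$$
Testing against a countable dense set of test functions shows that $u_\lambda$ is a $\lambda$-solution for $\nu_v$-almost every $\lambda\in J$. It is nonzero almost everywhere, because $\|1_\Delta(H)v\|^2=\nu_v(\Delta)$ in $L^2(M_X\,dx)$.

By the decay just proved, $\nu_v$-almost every $\lambda\in J$ is an eigenvalue. There are only countably many eigenvalues, so (a) follows.

**Dynamical localization.** Let $\{\psi_k\}$ be a real orthonormal eigenbasis of the range of $1_J(H)$. For $x,y\in\mathbb Z^3$, the supremum in (c), with $J$ in place of $I$, is at most $C\sum_kF_{\psi_k}(x)F_{\psi_k}(y)$. By (14), $\sum_k\|\psi_k\|_B^2\le C|B|$, so this sum is always bounded by a constant.

Let $L=|x-y|/10\ge L_0^2$. Outside the event of Proposition 9, one of the two balls is good at each eigenvalue. Then
$$\sum_kF_{\psi_k}(x)F_{\psi_k}(y)\le e^{-m_\infty L}\sum_k\|\psi_k\|_{B(x,L+1)}\|\psi_k\|_{B(y,L+1)}\le CL^3e^{-m_\infty L}.$$
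Taking expectations and covering by lattice balls proves (c). This completes the proof of Theorem 1. ∎

**Proof of Corollary 3.** (a) Each of $u$, $\partial_tu$ and $Hu$ is a sum of terms $f(H)1_I(H)u_i$, with $f$ bounded uniformly in $t$. Apply Theorem 1(c) and (13), and sum over unit balls.

(b) Put $X_L=X\cap B_L$. The difference $w=u_L-\psi\cos\omega t$ has zero data. It solves the equation for $X_L$ with source $(F_0+\operatorname{div}F_1)\cos\omega t$, where
$$F_0=\lambda(M_{X_L}-M_X)\psi,\qquad F_1=(A_{X_L}-A_X)\nabla\psi .$$
By Theorem 1(b) and (13), $\|F_0\|+\|F_1\|\le Ce^{-mL}$. In the energy identity, integrate the $F_1$ term by parts in time. This gives $\|\nabla_{t,x}w\|\le C(1+|t|)(\|F_0\|+\|F_1\|)$. ∎

## 8. Proof of Theorem 2

We return to the original units. Constants may depend on $\eta$, and $\gamma$ is the constant of Theorem 1 for $\eta/2$.

### Part (a)

Let $\lambda=\omega_M^2+4\pi nR\tau$ with $\eta\le\tau\le1-\eta$. The hypotheses give $(\omega_MR)^3\le\gamma'^2$. Hence $z^2\le\eta^{-2}\lambda R^2\le C\gamma'$, and
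$$\frac{\omega_M^2z^2}{nR}\le C\Big(\frac{\omega_M^3}n\,\omega_MR+\omega_M^2R^2\Big)\le C\gamma' .$$
Since $\lambda R/a=\lambda(1-1/\mu)=\lambda-\omega_M^2+O(\omega_M^2z^2)$, we get
$$\frac\lambda{4\pi na}=\tau+O(\gamma').$$
So $\mu>1$ and $a\le C(\omega_M^2/n+R)$. Consequently
$$na^3\le C\gamma',\qquad \lambda^{3/2}\le C\sqrt{\gamma'}\,n.\tag{15}$$
For small $\gamma'$, all the conditions defining $\mathcal I_{\eta/2}$ hold.

### Part (b)

We show that close pairs of bubbles supply the modes. Choose a large absolute constant $\Theta$, then a small constant $\sigma$, and finally $\gamma'$ small. Put $\ell=\sigma n^{-1/3}$.

As $\lambda$ decreases from the midpoint of the stop band to the point where $\mu=1$, the function $a(\lambda)$ increases continuously to infinity. By (15), there are $\lambda_1<\lambda_2$ in $\mathcal I_{\eta/2}$, both below the midpoint, with
$$a(\lambda_1)=10\ell,\qquad a(\lambda_2)=\sigma\ell>R .$$

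Let $H_L$ be the Dirichlet operator in $B_L$ containing only the $N$ bubbles centred in $B_{L-2\Theta\ell}$. Let $N'$ count those which have another centre within distance $2\sigma\ell$.

Call a pair $x_i,x_j$ of these $N$ centres a *dimer* if $2\ell<|x_i-x_j|<3\ell$ and no other centre lies within $2\Theta\ell$ of either. Let $D$ be the number of dimers. By (4), for large $L$,
$$\mathbb ED\ge c\sigma^3n|B_L|,\qquad \mathbb EN'\le C\sigma^6n|B_L|.\tag{16}$$

*Step 1: $H_L$ has at least $N-N'$ eigenvalues $\le\lambda_2$.* Around each of the $N-N'$ isolated centres, place the function $1_{B_b}\phi$ from Lemma 4(c), with $\lambda=\lambda_2$. These functions have disjoint supports, and $q_{\lambda_2}$ vanishes on their span. The min–max principle gives the claim.

*Step 2: $H_L$ has at most $N-D+C\lambda_1^{3/2}|B_L|$ eigenvalues $<\lambda_1$.* Let $v\in H^1_0(B_L)$. Let $\hat v$ be its harmonic replacement inside the bubbles, and let $[v]_j$ be its mean over $\partial B(x_j,R)$. By Lemma 4(a), with $\mu=\mu(\lambda_1)$,
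$$q_{\lambda_1}(v)\ge\|\nabla\hat v\|^2-\lambda_1\|\hat v\|^2-4\pi R\mu\sum_j[v]_j^2.\tag{17}$$
Impose $N-D$ linear conditions: $[v]_i+[v]_j=0$ for each dimer, and $[v]_j=0$ for every other bubble.

Write $\hat v=v_0+v_1$, where $v_1$ is the harmonic replacement of $\hat v$ in the balls $B(x_j,\ell)$ around the members of dimers. Then $\|\nabla\hat v\|^2=\|\nabla v_0\|^2+\|\nabla v_1\|^2$.

Put $\kappa=\sqrt{2\lambda_1}$. By (15), $\kappa\ell$ is small. Let $\mathcal E_j=\int_{B(x_j,\ell)}(|\nabla v_0|^2-\kappa^2v_0^2)$. Minimizing over $H_0^1(B(x_j,\ell))$ with $[v_0]_j$ fixed gives a radial minimizer, and hence
$$4\pi[v_0]_j^2\le\frac{\sin\kappa R\,\sin\kappa(\ell-R)}{\kappa R^2\sin\kappa\ell}\,\mathcal E_j\le\Big(\frac1R-\frac{0.9}\ell\Big)\mathcal E_j.\tag{18}$$

Next fix a dimer. Let $\Phi$ be the Newton potential of the difference of the uniform probability measures on $\partial B(x_i,\ell)$ and $\partial B(x_j,\ell)$. Then
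$$2\pi\|\nabla\Phi\|^2=\frac1\ell-\frac1{|x_i-x_j|}\le\frac2{3\ell},$$
and $|\nabla\Phi(x)|\le C\ell|x-x_i|^{-3}$ for $|x-x_i|\ge10\ell$.

Let $B^*=B(x_i,\Theta\ell)$, and let $\chi$ be a standard cutoff in $B^*$ equal to $1$ on the concentric ball of half the radius. By the mean value property,
$$[v_1]_i-[v_1]_j=\int\nabla\Phi\cdot\nabla\big(\chi\,(v_1-(v_1)_{B^*})\big).$$
By Poincaré's inequality, its modulus is at most $(\|\nabla\Phi\|+C\Theta^{-3/2}\ell^{-1/2})\|\nabla v_1\|_{B^*}$. For large $\Theta$ this gives
$$2\pi\big([v_1]_i-[v_1]_j\big)^2\le\frac{0.7}\ell\,\|\nabla v_1\|_{B^*}^2.\tag{19}$$

Since $a(\lambda_1)=10\ell$,
$$\frac1{R\mu}=\frac1R-\frac1{10\ell}=\Big(\frac1R-\frac{0.9}\ell\Big)+\frac{0.8}\ell .$$
Apply the inequality $(x+y)^2/(p+q)\le x^2/p+y^2/q$ with this splitting. By (18) and (19),
$$4\pi R\mu\big([v]_i^2+[v]_j^2\big)=2\pi R\mu\big([v]_i-[v]_j\big)^2\le\mathcal E_i+\mathcal E_j+\tfrac78\|\nabla v_1\|^2_{B^*}.$$
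The balls $B^*$ of different dimers are disjoint, and $\|\hat v\|^2\le2\|v_0\|^2+2\|v_1\|^2$. So (17) yields
$$q_{\lambda_1}(v)\ge\tfrac18\|\nabla v_1\|^2-2\lambda_1\|v_1\|^2 .$$
This is nonnegative if $v_1$ is orthogonal to the Dirichlet eigenfunctions of $-\Delta$ in $B_L$ with eigenvalue at most $16\lambda_1$. That imposes at most $C\lambda_1^{3/2}|B_L|$ further linear conditions on $v$, which proves Step 2.

*Step 3: infinite volume.* By Steps 1 and 2, (15) and (16), for large $L$,
$$\mathbb E\operatorname{tr}1_{[\lambda_1,\lambda_2]}(H_L)\ge\big(c\sigma^3-C\sigma^6-C\sqrt{\gamma'}\big)n|B_L|\ge c'n|B_L|.$$

For every even Schwartz function $\varphi$ we have, uniformly in $X$,
$$|B_L|^{-1}\Big(\|\varphi(\sqrt H)1_{B_L}\|_{\rm HS}^2-\|\varphi(\sqrt{H_L})\|_{\rm HS}^2\Big)\to0\qquad(L\to\infty).$$
Indeed, suppose first that $\hat\varphi$ has compact support. By finite propagation speed, the two operators agree on functions supported at least a fixed distance inside $B_L$. The remaining boundary layer is controlled by (14), which also holds for $H_L$. The general case follows by density and (14).

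Finally, choose $0\le\varphi\le1$ so that $\varphi(\sqrt\lambda)$ equals $1$ on $[\lambda_1,\lambda_2]$ and vanishes outside $\mathcal I_{\eta/2}$. This proves (b). ∎
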